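\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\hgl}{\widehat{\mathfrak{gl}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fock}{Fock}

\begin{document}

\title[Modular affine characters at non-integral level]
{Irreducible characters of modular affine Lie algebras of type $A$ at non-integral level}
\author{Claude}
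\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero the vacuum module of an affine Lie algebra is irreducible at every irrational level. In characteristic $p$ the analogous statement, for levels outside the prime field, fails even after the $p$-center is factored out. We prove that, in type $A$ and for odd $p$, an irreducible character at such a level is an explicit Fock character times the critical level character with the same highest weight, in which $q$ is replaced by $q^p$. This holds for every level outside the prime field and every integral highest weight, in particular for the simple affine vertex algebra. In the first part of the paper we bound characters from below by a contraction, and from above by a free field realization. In the second part we use the affine Yangian to express characters through ranks of a residue pairing. Localizing this pairing, we compare $\hgl_N$ at a non-integral level with $\hgl_{pN}$ at the critical level, and the two bounds meet.
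\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Affine Lie algebras, their highest weight modules and their vertex algebras can be defined over any field, but in positive characteristic few irreducible characters are known. This paper deals, in type $A$, with the levels which do not lie in the prime field.

We begin with the definitions. Let $\F$ be an algebraically closed field of characteristic $p>2$. For $N\geq1$ and $\kappa\in\F$ put $k=\kappa-N$, and let $\hgl_N^{\,\kappa}$ be the central extension of $\gl_N\otimes\F[t,t^{-1}]$ with the bracket
\begin{equation}\label{eq:bracket}
[X(m),Y(n)]=[X,Y](m+n)+m\,\delta_{m,-n}\big(k\tr XY+\tr X\tr Y\big)\mathbf 1 .
\end{equation}
Here $X(n)=X\otimes t^n$, and $\mathbf 1$ acts as the identity in all modules. The bilinear form in \eqref{eq:bracket} equals $\kappa\tr XY-\frac12K(X,Y)$, where $K$ is the Killing form. Thus $k$ is the usual level of $\widehat{\mf{sl}}_N$, and $\kappa=0$ is the \emph{critical} level. We call the level \emph{non-integral} if $\kappa\notin\F_p$.

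We grade this algebra by monomials, giving $E_{ab}(n)$ the degree $q^{-n}\xi_a/\xi_b$. Let $\mf n_+$ be the span of the $E_{ab}(n)$ with $n>0$, or with $n=0$ and $a<b$, and let $\mf n_-$ be the opposite subalgebra. For $\lambda\in\F^N$, the Verma module is generated by a vector $v$ of degree $1$ with $\mf n_+v=0$ and $E_{aa}(0)v=\lambda_av$. Let $L^N_\kappa(\lambda)$ be its quotient by the maximal proper graded submodule, and let
$$
\chi^N_\kappa(\lambda)=\chi^N_\kappa(\lambda;\xi,q)=\sum_d\dim L^N_\kappa(\lambda)_d\cdot d
$$
be the character of this quotient. A weight $\lambda\in\F_p^N$ is called \emph{integral}. For $\lambda=0$ we get the simple affine vertex algebra.

The problem is to find these characters. Mathieu \cite{Mat} solved it for the highest weight $-\rho$ at the critical level. Arakawa and Wang \cite{AW} interpreted his formula through baby Wakimoto modules, and studied the $p$-center of the affine vertex algebra. Jiao, Li and Mu \cite{JLM} considered the quotient by the $p$-center, and made a conjecture on its simplicity \cite[Conjecture 6.8]{JLM}. Arakawa, Topley and Villarreal \cite{ATV} disproved it, by finding an additional central vector for $\mf{sl}_2$ and $p=3$, at an arbitrary level. Recently Dhillon and Losev \cite{DL} determined the Harish-Chandra center at non-critical level, for $p$ larger than the Coxeter number: it is the algebra of functions on opers on the Frobenius twisted disc. They name the study of the corresponding category $\mathcal O$ as one of their motivations. Central elements give upper bounds for the irreducible characters, but do not determine them. As far as we know, it was open even whether these characters are the same at all non-integral levels.

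Write $[x]=1+x+\dots+x^{p-1}$ and
\begin{equation}\label{eq:P}
P_N(\xi,q)=\prod_{n\geq1,\ p\nmid n}\ \prod_{a,b=1}^N\,[q^n\xi_a/\xi_b].
\end{equation}
Our main result, Theorem \ref{th:main}, gives the formula
\begin{equation}\label{eq:main}
\chi^N_\kappa(\lambda;\xi,q)=P_N(\xi,q)\,\chi^N_0(\lambda;\xi,q^p)
\end{equation}
for all $N$, all odd $p$, all $\kappa\notin\F_p$ and all integral $\lambda$.

Consequently, for integral weights all non-integral levels have the same irreducible characters, and they have the same decomposition numbers as the critical level. We do not compute the critical level characters in general, and we do not treat types other than $A$. Where the critical character is available, \eqref{eq:main} is a closed formula. This is the case for the vacuum module when $p$ divides $N$ or $N+1$, and for Mathieu's weight; see Section \ref{sec:examples}.

The shape of \eqref{eq:main} can be explained as follows. A non-integral level defines a non-zero $p$-character, whose centralizer is $\gl_N\otimes\F[t^p,t^{-p}]$. For a reductive Lie algebra, the representations with a semisimple $p$-character are reduced to those of its centralizer by parabolic induction \cite{WK,FP}. In our case the centralizer is not a Levi subalgebra, so this method is not available. One can still rescale the $p$-character, as in \cite{PS}, but this gives only an inequality, and only at a transcendental level. Related phenomena are known for rational Cherednik algebras \cite{BFG}; in particular, a Fock factor is split off by a degeneration in \cite{BC}.

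In Section \ref{sec:2} we prove the inequality just mentioned, and we recall the upper bound provided by Wakimoto modules.

In Section \ref{sec:3} we study a bilinear form given by iterated residues. Forms of this kind go back to Enriquez \cite{Enr}, and Negu\c t \cite{Neg} used them to describe the simple modules of quantum loop algebras. We show that the rank of the form depends only on a configuration of zeros and poles. This is an elementary counterpart of the passage to graded quiver varieties \cite{Nak}.

In Section \ref{sec:4} we use the evaluation map of Guay and Kodera \cite{Gua,Kod2} to identify $\chi^N_\kappa(\lambda)$ with the generating series of such ranks.

In Section \ref{sec:5} we show that the configuration of $\hgl_N$ at a non-integral level is covered, trivially and with $p$ sheets, by that of $\hgl_{pN}$ at the critical level. This bounds the $p$-th power of the left side of \eqref{eq:main} by the $p$-th power of the right side, and the theorem follows.

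Inequalities between power series are meant coefficientwise. We put $\xi_{a+N}=q\xi_a$ and $q_i=\xi_{i+1}/\xi_i$, so that all characters lie in $\Z[[q_1,\dots,q_N]]$.

\section{Fock modules and two estimates for characters}\label{sec:2}

\subsection{Highest weight modules and Fock modules}\label{sec:2.1}

Let $v^*$ be the homogeneous linear function on the Verma module with $v^*(v)=1$. The dimension of $L^N_\kappa(\lambda)_d$ is the rank of the Shapovalov pairing
$$
U(\mf n_+)_{d^{-1}}\times U(\mf n_-)_d\to\F,\qquad (x,y)\mapsto v^*(xyv).
$$
Hence characters do not change when $\F$ is extended. If a graded module $W$ contains a highest weight vector of weight $\lambda$ and degree $1$, then $\ch W\geq\chi^N_\kappa(\lambda)$. For $c\in\F$, let $\lambda+c=(\lambda_1+c,\dots,\lambda_N+c)$. Twisting by $X(n)\mapsto c\,\delta_{n,0}\tr X$ shows that
\begin{equation}\label{eq:shift}
\chi^N_\kappa(\lambda+c)=\chi^N_\kappa(\lambda).
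\end{equation}

Let $\mf m=\mf m_+\oplus\mf m_-$ be a graded space with a skewsymmetric form, such that $\mf m_\pm$ are isotropic and have dual homogeneous bases. Its Heisenberg algebra acts on
$$
\Fock(\mf m)=S(\mf m_-)/(y^p\mid y\in\mf m_-),
$$
with $\mf m_-$ acting by multiplications and $\mf m_+$ by derivations. On truncated polynomials in finitely many variables these operators generate the full matrix algebra. Therefore all endomorphisms of the module $\Fock(\mf m)$ are scalars, and, for a vector space $W$, all submodules of $\Fock(\mf m)\otimes W$ have the form $\Fock(\mf m)\otimes W'$. The character of $\Fock(\mf m)$ is $\prod[\deg y]$, the product over a basis of $\mf m_-$. In particular,
\begin{equation}\label{eq:rank1}
\chi^1_\kappa(\lambda)=P_1\ \text{ for }\kappa\neq0,\qquad \chi^1_0(\lambda)=1 .
\end{equation}

For $N=N'+N''$ we write $\lambda=(\lambda',\lambda'')$ and
$$
Q_{N',N''}(\xi,q)=\prod_{n\geq0}\ \prod_{1\leq a\leq N'<i\leq N}[q^n\xi_i/\xi_a]\,[q^{n+1}\xi_a/\xi_i].
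$$
In this situation $\chi^{N'}_\kappa(\lambda')$ is taken in the variables $\xi_1,\dots,\xi_{N'},q$, and $\chi^{N''}_\kappa(\lambda'')$ in the variables $\xi_{N'+1},\dots,\xi_N,q$.

\subsection{Contractions and the lower bound}

\begin{proposition}\label{prop:lower}
Let $\lambda\in\F^N$, and let $\tau$ be transcendental over $\F$.
\begin{enumerate}[(a)]
\item $\chi^N_\tau(\lambda;\xi,q)\geq P_N(\xi,q)\,\chi^N_0(\lambda;\xi,q^p)$.
\item For $\kappa\in\F$, we have
$\chi^N_\kappa(\lambda'+\tau,\lambda'')\geq Q_{N',N''}\,\chi^{N'}_\kappa(\lambda')\,\chi^{N''}_\kappa(\lambda'')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Denote by $\omega_\kappa$ the cocycle in \eqref{eq:bracket}. In case (a) put $\kappa=0$ and
$$
\mf l=\gl_N\otimes\F[t^{\pm p}],\qquad B(X(m),Y(n))=m\,\delta_{m,-n}\tr XY .
$$
In case (b), let $D$ be the projector onto the first $N'$ coordinates, and put
$$
\mf l=(\gl_{N'}\oplus\gl_{N''})\otimes\F[t^{\pm1}],\qquad B(X(m),Y(n))=\delta_{m,-n}\tr (D[X,Y]).
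$$
In both cases the left side is the character of the irreducible module with highest weight $\lambda$ over the central extension with cocycle $\omega_\kappa+\tau B$. In case (b) one sees this by replacing $X(0)$ with $X(0)-\tau\tr(DX)\mathbf 1$.

Let $\mf m$ be the span of those $E_{ab}(n)$ which are not in $\mf l$, and let $\mf m_\pm=\mf m\cap\mf n_\pm$. The kernel of $B$ is $\mf l$, and on $\mf m$ the form $B$ is non-degenerate and $\mf l$-invariant. Also $[\mf l,\mf m]\subset\mf m$ and $\omega_\kappa(\mf l,\mf m)=0$.

Write $\tau=\hbar^{-2}$ and multiply the basis of $\mf m$ by $\hbar$. The structure constants now lie in $\F[\hbar]$, hence so do the entries of the Shapovalov matrices in the PBW bases. At $\hbar=0$ we get the semidirect product of $\mf l$, extended by $\omega_\kappa$, and of the Heisenberg algebra of $(\mf m,B)$. Ranks can only drop under specialization. So it suffices to show that the right side is the irreducible character of this semidirect product with highest weight $\lambda$.

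Let $\{y_\alpha\}$ be the basis of $\mf m$, and define $y^\alpha$ by $B(y^\alpha,y_\beta)=\delta_{\alpha\beta}$. For $x\in\mf l$, the operator
$$
s(x)=\tfrac12\sum_\alpha :\![x,y_\alpha]\,y^\alpha\!:
$$
on $\Fock(\mf m)$ satisfies $[s(x),y]=[x,y]$ for $y\in\mf m$. It kills the vector $1$ if $x\in\mf n_+$ or $x=E_{aa}(0)$. The operator $\eta(x,x')=[s(x),s(x')]-s([x,x'])$ commutes with $\mf m$, so it is a scalar, which vanishes unless the degrees of $x$ and $x'$ cancel. For $x\in\mf n_+$ and $x'\in\mf n_-$, applying it to $1$ gives
$$
\eta(x,x')=-\tfrac12\tr_{\mf m_+}\big(\pi_+\circ\ad x\circ\pi_-\circ\ad x'\big),
$$
where $\pi_\pm$ are the projections onto $\mf m_\pm$.

In case (a), for $x=X(pm)$ and $x'=Y(-pm)$, the trace is taken over the $(p-1)m$ modes $0<n<pm$ prime to $p$. Hence $\eta=\frac m2K(X,Y)$, while $\omega_0$ vanishes on $\mf l$. So $X(pm)\mapsto X(m)$ identifies $\omega_0-\eta$ with the cocycle of $\hgl_N^{\,0}$.

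In case (b), for $x=X(m)$ and $x'=Y(-m)$, the trace is taken over $m$ modes of each off-diagonal block. Hence $\eta=-\frac m2(K-K_{\mf l})(X,Y)$, where $K_{\mf l}$ is the Killing form of $\gl_{N'}\oplus\gl_{N''}$. So $\omega_\kappa-\eta$ is the sum of the cocycles of $\hgl_{N'}^{\,\kappa}$ and $\hgl_{N''}^{\,\kappa}$.

Let $L'$ be the irreducible module with highest weight $\lambda$ over $\mf l$, extended by $\omega_\kappa-\eta$. The semidirect product acts on $\Fock(\mf m)\otimes L'$, with $x\in\mf l$ acting as $s(x)\otimes1+1\otimes x$. This module is irreducible by Section \ref{sec:2.1}, it has highest weight $\lambda$, and it has the required character.
\end{proof}

\subsection{Wakimoto modules and the upper bound}

\begin{proposition}\label{prop:upper}
For all $\kappa\in\F$ and $(\lambda',\lambda'')\in\F^{N}$, we have
$$
\chi^N_\kappa(\lambda',\lambda'')\leq Q_{N',N''}\,\chi^{N'}_\kappa(\lambda')\,\chi^{N''}_\kappa(\lambda'').
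$$
\end{proposition}

\begin{proof}
We use the parabolic free field realization of \cite{FF}, truncated as in \cite{AW}. Let $a,b$ run over $1,\dots,N'$, and $i,j$ over $N'+1,\dots,N$. Consider the Heisenberg algebra with the non-zero brackets
$$
[\beta_{ai}(m),\gamma_{jb}(n)]=\delta_{ab}\,\delta_{ij}\,\delta_{m,-n}.
$$
Give $\beta_{ai}(n)$ and $\gamma_{ia}(n)$ the degrees of $E_{ai}(n)$ and $E_{ia}(n)$. Let $\beta_{ai}(n)$ with $n\geq0$, and $\gamma_{ia}(n)$ with $n>0$, be the annihilation operators. The resulting Fock module has character $Q_{N',N''}$.

Tensor it with $L^{N'}_\kappa(\lambda')\otimes L^{N''}_\kappa(\lambda'')$, and denote the generators acting on these two factors by $A_{ab}(n)$ and $A_{ij}(n)$. Form the fields $\gamma=\sum\gamma(n)w^{-n}$ and $\beta=\sum\beta(n)w^{-n-1}$, and form the fields $A$ and $E$ like $\beta$. Put
\begin{align*}
E_{ai}&=\beta_{ai},\qquad
E_{ab}=A_{ab}-\sum_i:\!\gamma_{ib}\beta_{ai}\!:\,,\qquad
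E_{ij}=A_{ij}+\sum_a:\!\gamma_{ia}\beta_{aj}\!:\,,\\
E_{ia}&=\sum_b\gamma_{ib}A_{ba}-\sum_j\gamma_{ja}A_{ij}
-\sum_{b,j}:\!\gamma_{ib}\gamma_{ja}\beta_{bj}\!:+\,k\,\partial_w\gamma_{ia}.
\end{align*}
By Wick's formula these fields satisfy \eqref{eq:bracket}. The verification involves no division, so it is valid over $\F$. The vector $1\otimes v\otimes v$ is a highest weight vector of weight $(\lambda',\lambda'')$, and the claim follows.
\end{proof}

\section{The residue pairing and its localization}\label{sec:3}

\subsection{Local data}

Consider the ring obtained from $\F[[y_1,\dots,y_m]]$ by inverting all $y_a$ and $y_a-y_b$. For $a>b$ we expand $(y_a-y_b)^{-1}$ in powers of $y_b/y_a$, and we denote by $\res$ the coefficient of $(y_1\cdots y_m)^{-1}$. If the denominator of a fraction has degree $e$, then its residue depends only on the homogeneous component of degree $e-m$ of the numerator.

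A \emph{local datum} consists of a set $X$ of letters, a variable $q_\alpha\in\{q_1,\dots,q_N\}$ for each letter $\alpha$, and non-zero Laurent series $\Psi_\alpha,\Phi_{\alpha\beta}\in\F((y))$ such that $\Phi_{\alpha\beta}(y)\Phi_{\beta\alpha}(-y)=1$. For words $\boldsymbol\alpha,\boldsymbol\beta\in X^m$ and $f,g\in\F[[y_1,\dots,y_m]]$, put
\begin{multline}\label{eq:pairing}
\langle g,f\rangle_{\boldsymbol\beta,\boldsymbol\alpha}
=\sum_\sigma\res\Big(f(y_1,\dots,y_m)\,g(y_{\sigma^{-1}(1)},\dots,y_{\sigma^{-1}(m)})\\
\times\prod_a\Psi_{\alpha_a}(y_a)
\prod_{a>b,\ \sigma(a)>\sigma(b)}\Phi_{\alpha_a\alpha_b}(y_a-y_b)\Big),
\end{multline}
where the sum is over all $\sigma\in S_m$ with $\beta_{\sigma(a)}=\alpha_a$ for every $a$.

For a multiset $\mathbf d$ of $m$ letters, \eqref{eq:pairing} is a bilinear form on the direct sum of copies of $\F[[y_1,\dots,y_m]]$ indexed by the orderings of $\mathbf d$. It factors through jets of bounded order, so it has finite rank $r(\mathbf d)$. The \emph{rank series} of the datum is
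$$
R(X)=\sum_{\mathbf d}r(\mathbf d)\prod_{\alpha\in\mathbf d}q_\alpha,
$$
with $r(\emptyset)=1$. Its coefficients will be finite in all cases that we use.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(a)]
\item The series $R(X)$ depends on $\Psi$ and $\Phi$ only through the orders $\ord\Psi_\alpha$, the orders $\ord\Phi_{\alpha\beta}$ for $\alpha\neq\beta$, and the series $\Phi_{\alpha\alpha}$.
\item If $X=\bigsqcup X_s$, and $\ord\Phi_{\alpha\beta}=0$ whenever $\alpha$ and $\beta$ lie in different parts, then $R(X)=\prod R(X_s)$.
\item If no $\Psi_\alpha$ has a pole, then $R(X)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two data as in (a) are related by $\Psi'_\alpha=U_\alpha\Psi_\alpha$ and $\Phi'_{\alpha\beta}=U_{\alpha\beta}\Phi_{\alpha\beta}$, where all $U$'s are units of $\F[[y]]$, $U_{\alpha\alpha}=1$, and $U_{\alpha\beta}(y)U_{\beta\alpha}(-y)=1$. Order $X$ totally. Let $C_{\alpha\beta}=U_{\alpha\beta}$ for $\alpha>\beta$, and $C_{\alpha\beta}=1$ otherwise. Then $U_{\alpha\beta}(y)=C_{\alpha\beta}(y)/C_{\beta\alpha}(-y)$ for all $\alpha,\beta$. Multiply $f$ and $g$ by the units
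$$
\prod_aU_{\alpha_a}(y_a)\prod_{a>b}C_{\alpha_a\alpha_b}(y_a-y_b)
\qquad\text{and}\qquad
\prod_{a>b}C_{\beta_b\beta_a}(y_b-y_a)^{-1},
$$
respectively. In the summand of \eqref{eq:pairing} labeled by $\sigma$, a pair $a>b$ acquires the factor $U_{\alpha_a\alpha_b}(y_a-y_b)$ if $\sigma(a)>\sigma(b)$, and the factor $1$ otherwise. Hence the two forms differ by invertible linear maps, which proves (a).

In (b) we may assume, by (a), that $\Phi_{\alpha\beta}=1$ for letters in different parts. Then, for monomials $f$ and $g$, both the sum over $\sigma$ and the residue split into factors belonging to the parts. The result does not depend on how the parts are interleaved in $\boldsymbol\alpha$ and $\boldsymbol\beta$. So, on polynomials, the form is the pullback of the tensor product of the forms of the parts under a surjective map. Hence ranks multiply.

In (c) we have to take residues of fractions whose numerator is a polynomial and whose denominator is a product of differences $y_a-y_b$. By partial fractions in $y_m$, the coefficient of $y_m^{-1}$ is a fraction of the same kind in $y_1,\dots,y_{m-1}$. For $m=1$ such a fraction is a polynomial, and its residue is zero.
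\end{proof}

\subsection{Rational data}

A \emph{rational datum} consists of non-zero rational functions $\psi_i,\varphi_{ij}\in\F(x)$, $1\leq i,j\leq N$, such that $\varphi_{ij}(x)\varphi_{ji}(-x)=1$. Denote by $\Res$ the coefficient of $(z_1\cdots z_m)^{-1}$ in the expansion of a rational function for $1\ll z_1\ll\dots\ll z_m$.

For words $\mathbf i,\mathbf j\in\{1,\dots,N\}^m$ and polynomials $f,g\in\F[z_1,\dots,z_m]$, we define $\langle g,f\rangle_{\mathbf j,\mathbf i}$ by formula \eqref{eq:pairing}, with $\Res,z,\psi,\varphi$ in place of $\res,y,\Psi,\Phi$. Attaching $q_i$ to the letter $i$, we obtain a rank series $R(\psi,\varphi)$ as before.

The \emph{localization} of a rational datum is the local datum with $X=\{1,\dots,N\}\times\F$ and
$$
q_{(i,c)}=q_i,\qquad\Psi_{(i,c)}(y)=\psi_i(c+y),\qquad
\Phi_{(i,c),(j,c')}(y)=\varphi_{ij}(c-c'+y).
$$

\begin{proposition}\label{prop:loc}
A rational datum and its localization have the same rank series, and its coefficients are finite.
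\end{proposition}

\begin{proof}
Let $H$ be a rational function whose denominator is a product of factors of the form $z_a-c$ and $z_a-z_b-c$. We claim that
\begin{equation}\label{eq:resthm}
\Res H=\sum_{\mathbf c\in\F^m}\res H(\mathbf c+y),
\end{equation}
and that only finitely many $\mathbf c$, determined by the denominator, can contribute.

Decompose $H$ into partial fractions in $z_m$. We get terms $H'z_m^r$ and $H'(z_m-\ell)^{-r}$, where $\ell$ is either a constant or $z_b$ plus a constant. Here $H'$ is a function of the same kind in $z_1,\dots,z_{m-1}$, with a denominator determined by that of $H$. Only the terms $H'(z_m-\ell)^{-1}$ contribute to either side of \eqref{eq:resthm}. For such a term the coefficient of $z_m^{-1}$ is $H'$. At a point $\mathbf c=(\mathbf c',c_m)$, the coefficient of $y_m^{-1}$ is the expansion of $H'$ at $\mathbf c'$ if $c_m=\ell(\mathbf c')$, and it is zero otherwise. The claim follows by induction on $m$.

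Applying \eqref{eq:resthm} to each summand of the pairing, we get
$$
\langle g,f\rangle_{\mathbf j,\mathbf i}
=\sum_{\mathbf b,\mathbf c\in\F^m}\big\langle g(\mathbf b+y),f(\mathbf c+y)\big\rangle_{(\mathbf j,\mathbf b),(\mathbf i,\mathbf c)} .
$$
Only finitely many of the local forms on the right are non-zero, and they factor through jets of bounded order. A polynomial can have arbitrary jets of bounded order at finitely many points. Hence the rational form is the pullback of the direct sum of the local forms under a surjective map, and the ranks agree.
\end{proof}

\section{The affine Yangian and characters as rank series}\label{sec:4}

Throughout this section $N\geq3$.

\subsection{The evaluation map}

We extend the indices of matrix units and of weights to all integers, by putting, for $1\leq a,b\leq N$,
\begin{equation}\label{eq:periodic}
e_{a+mN,\,b+nN}=E_{ab}(n-m)-mk\,\delta_{ab}\,\delta_{mn}\mathbf 1,\qquad
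\lambda_{a+mN}=\lambda_a-mk .
\end{equation}
Then $e_{a,a}v=\lambda_av$ for all $a$, and $e_{a,b}\in\mf n_+$ for $a<b$. For $1\leq i\leq N$ define
\begin{equation}\label{eq:ev}
\begin{gathered}
x^+_{i,0}=e_{i,i+1},\qquad x^-_{i,0}=e_{i+1,i},\qquad h_{i,0}=e_{i,i}-e_{i+1,i+1},\\
x^+_{i,1}=\sum_{a\leq i}e_{i,a}e_{a,i+1},\qquad
x^-_{i,1}=\sum_{a\leq i}e_{i+1,a}e_{a,i},\\
h_{i,1}=\sum_{a\leq i}\big(e_{i,a}e_{a,i}-e_{i+1,a}e_{a,i+1}\big)-e_{i,i}e_{i+1,i+1}.
\end{gathered}
\end{equation}
On each vector of a highest weight module these sums are finite. We also put
\begin{equation}\label{eq:phi}
\begin{gathered}
\varphi_{ii}(x)=\frac{x-1}{x+1},\qquad
\varphi_{i,i+1}(x)=\frac{x+1}{x},\qquad
\varphi_{i+1,i}(x)=\frac{x}{x-1},\\
\varphi_{N1}(x)=\frac{x+k+1}{x+k},\qquad
\varphi_{1N}(x)=\frac{x-k}{x-k-1},\qquad
\psi_i(x)=\frac{x-\lambda_{i+1}}{x-\lambda_i}.
\end{gathered}
\end{equation}
Here the indices of $\varphi$ and $\psi$ lie in $\{1,\dots,N\}$, and $\varphi_{ij}=1$ for all other pairs. This is a rational datum. We denote its rank series by $R^N_\kappa(\lambda)$.

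\begin{theorem}[Guay, Kodera]\label{th:ev}
The operators \eqref{eq:ev} on $L^N_\kappa(\lambda)$ extend to a family of operators $x^\pm_{i,r}$, $h_{i,r}$, $r\geq0$, of degrees $q_i^{\mp1}$ and $1$, with the following property. Let $h_i(u)=1+\sum_rh_{i,r}u^{-r-1}$, and let $x^\pm_i(z^r)=x^\pm_{i,r}$, extended linearly to $f\in\F[z]$. Then
\begin{align}
[x^+_{i,r},x^-_{j,s}]&=\delta_{ij}\,h_{i,r+s},\label{eq:Y1}\\
h_i(u)\,x^\pm_j(f)&=x^\pm_j\big(f(z)\,\varphi_{ij}(u-z)^{\mp1}\big)\,h_i(u),\label{eq:Y2}
\end{align}
where $\varphi_{ij}(u-z)^{\mp1}$ is expanded in powers of $u^{-1}$.
\end{theorem}

\begin{proof}
Over $\mathbb C$, the affine Yangian of $\widehat{\mf{sl}}_N$ with parameters $\varepsilon_1=-k/N$, $\varepsilon_2=1-\varepsilon_1$ has an evaluation homomorphism to the completed enveloping algebra of \eqref{eq:bracket}. It was found in \cite{Gua} and proved in \cite{Kod2}; see the correction to the latter for the term $\tr X\tr Y$. After a shift of the spectral variable at each node, which removes the linear terms from the generators with $r=1$, the homomorphism is given by \eqref{eq:ev}. Equations \eqref{eq:Y1} and \eqref{eq:Y2} are then among the defining relations of the Yangian, written with generating series. So the statement holds for all complex Verma modules.

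Take $i$ with $i+1\equiv j\pmod N$. The coefficient of $u^{-2}$ in \eqref{eq:Y2} expresses $x^\pm_{j,r+1}$ through $x^\pm_{j,r}$, $h_{i,0}$ and $h_{i,1}$, with coefficients in $\Z[k]$. Together with \eqref{eq:Y1}, this defines all the operators on the Verma module over the ring $\Z[k,\lambda_1,\dots,\lambda_N]$. The relations become polynomial identities which hold at all complex points, so they hold after specialization to $\F$. By construction the operators preserve all submodules, hence they act on $L^N_\kappa(\lambda)$.
\end{proof}

\subsection{Matrix coefficients}

For words $\mathbf i,\mathbf j$ of length $m$, define operators depending linearly on a polynomial by
$$
x^-_{\mathbf i}(z_1^{r_1}\cdots z_m^{r_m})=x^-_{i_m,r_m}\cdots x^-_{i_1,r_1},\qquad
x^+_{\mathbf j}(z_1^{s_1}\cdots z_m^{s_m})=x^+_{j_1,s_1}\cdots x^+_{j_m,s_m}.
$$

\begin{lemma}\label{lem:coef}
We have $v^*\big(x^+_{\mathbf j}(g)\,x^-_{\mathbf i}(f)\,v\big)=\langle g,f\rangle_{\mathbf j,\mathbf i}$.
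\end{lemma}

\begin{proof}
By \eqref{eq:ev}, $x^-_{i,1}v=\lambda_i\,x^-_{i,0}v$. Applying $x^+_{i,r}$ gives $h_{i,r+1}v=\lambda_ih_{i,r}v$. Since $h_{i,0}v=(\lambda_i-\lambda_{i+1})v$, we get $h_i(u)v=\psi_i(u)v$. Now \eqref{eq:Y1} and \eqref{eq:Y2} give
$$
x^+_{j,s}\,x^-_{\mathbf i}(f)v=\sum_{a:\ i_a=j}
x^-_{\mathbf i\setminus a}\Big(\Res_{z_a}\,z_a^s\,f\,\psi_j(z_a)\prod_{b<a}\varphi_{j\,i_b}(z_a-z_b)\Big)v .
$$
Here $\mathbf i\setminus a$ is the word with the $a$-th letter removed, and $\Res_{z_a}$ is the coefficient of $z_a^{-1}$ in the expansion at infinity. Apply this $m$ times, and write $\sigma(a)=n$ if the $a$-th letter is removed by $x^+_{j_n,s_n}$. A pair $a>b$ contributes a factor exactly when $a$ is removed before $b$, that is, when $\sigma(a)>\sigma(b)$. The result is \eqref{eq:pairing}.
\end{proof}

In characteristic zero, Kodera \cite{Kod1} showed that the evaluation map has dense image. We need the following version of this fact.

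\begin{lemma}\label{lem:dense}
Let $k\neq0$. A subspace $W\subset L^N_\kappa(\lambda)$ which is stable under all $x^\pm_{i,r}$ is an $\hgl_N^{\,\kappa}$-submodule.
\end{lemma}

\begin{proof}
The elements $x^\pm_{i,0}$ generate $\mf{sl}_N\otimes\F[t^{\pm1}]$ modulo the center, so $W$ is stable under $X(n)$ for $X\in\mf{sl}_N$. It remains to treat $J(n)$, where $J=E_{33}$.

Let $\mf{sl}_2$ be the span of $E_{12}$, $E_{21}$ and $H=E_{11}-E_{22}$. Its loops commute with all $J(n)$. For $X\in\mf{sl}_2$ put $T_n(X)=\sum_{s\in\Z}J(-s)X(s+n)$. Then
$$
[T_n(X),Y(m)]=T_{n+m}([X,Y])-mk\tr(XY)\,J(n+m),\qquad Y\in\mf{sl}_2 .
$$
The terms of $x^+_{1,1}$ which involve diagonal matrices are
$$
\sum_{s\geq0}E_{11}(-s)E_{12}(s)+\sum_{s\geq1}E_{12}(-s)E_{22}(s).
$$
Hence $x^+_{1,1}-T_0(E_{12})$ is a locally finite sum of products of traceless loops, and $T_0(E_{12})$ preserves $W$. So does $T_n(E_{12})=-\frac12[T_0(E_{12}),H(n)]$, and so does
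$$
[T_n(E_{12}),E_{21}(0)]-[T_{n-1}(E_{12}),E_{21}(1)]=kJ(n).\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:rank}
We have $R^N_\kappa(\lambda)\leq\chi^N_\kappa(\lambda)$, with equality if $k\neq0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:coef}, the residue pairing in degree $d$ factors through $L^N_\kappa(\lambda)_d$. This gives the inequality.

Let $W_1$ be the span of the vectors $x^-_{\mathbf i}(f)v$, and let $W_2$ be the common kernel of the linear functions $v^*\circ x^+_{\mathbf j}(g)$. By \eqref{eq:Y1} and \eqref{eq:Y2}, both are graded subspaces stable under all $x^\pm_{i,r}$. Moreover $v\in W_1$ and $v\notin W_2$. If $k\neq0$, Lemma \ref{lem:dense} gives $W_1=L^N_\kappa(\lambda)$ and $W_2=0$. Hence the rank in degree $d$ is $\dim L^N_\kappa(\lambda)_d$.
\end{proof}

\section{Computation of the characters at non-integral level}\label{sec:5}

\subsection{Reduction to the critical level}

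Let $\kappa\notin\F_p$. We say that $\lambda\in\F^N$ is \emph{non-resonant} for $\kappa$ if
$$
\lambda_a-\lambda_b\notin\F_p+j\kappa\qquad\text{for }1\leq a,b\leq N,\ \ 1\leq j\leq p-1 .
$$
Integral weights are non-resonant for every $\kappa\notin\F_p$.

\begin{theorem}\label{th:main}
Let $p$ be odd and $N\geq1$. Let $\kappa\notin\F_p$, and let $\lambda$ be non-resonant for $\kappa$. Then
$$
\chi^N_\kappa(\lambda;\xi,q)=P_N(\xi,q)\,\chi^N_0(\lambda;\xi,q^p).
$$
\end{theorem}

The proof rests on a comparison of the ranks $N$ and $pN$. The sequence $(\lambda_a)_{a\in\Z}$ in \eqref{eq:periodic} has period $pN$. Let
$$
\Lambda=(\lambda_1,\dots,\lambda_{pN})=\big(\lambda,\ \lambda-k,\ \dots,\ \lambda-(p-1)k\big)\in\F^{pN}.
$$
For a power series $S$ in $q_1,\dots,q_{pN}$, let $\overline S$ be the series in $q_1,\dots,q_N$ obtained by putting $q_{i+N}=q_i$. This substitution sends the variables $\xi_{a+jN}$ and $q$ of $\hgl_{pN}$ to $q^j\xi_a$ and $q^p$, and it preserves inequalities.

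\begin{lemma}\label{lem:cover}
Let $N\geq3$ and $\kappa\notin\F_p$.
\begin{enumerate}[(a)]
\item For every $\lambda\in\F^N$ we have $\overline{R^{pN}_0(\Lambda)}=R^N_\kappa(\lambda)^p$.
\item If $\kappa'\notin\F_p$, and $\lambda$ is non-resonant for both $\kappa$ and $\kappa'$, then $R^N_\kappa(\lambda)=R^N_{\kappa'}(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:loc} we may pass to localizations. The set of letters of the localization of \eqref{eq:phi} can be written as
$$
X=(\Z\times\F)\big/\big((i+N,c)\sim(i,c+k)\big).
$$
Let $\alpha$ be the class of $(i,c)$, for any $i\in\Z$. From \eqref{eq:periodic} and \eqref{eq:phi} we read off that
\begin{equation}\label{eq:orders}
\begin{aligned}
&\Phi_{\alpha\alpha}(y)=\frac{y-1}{y+1},\qquad
\ord\Psi_\alpha=\delta_{c,\lambda_{i+1}}-\delta_{c,\lambda_i},\\
&\ord\Phi_{\alpha\beta}=
\begin{cases}
\ \ 1&\text{for }\beta=(i,c-1),\ (i+1,c+1),\ (i-1,c),\\
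-1&\text{for }\beta=(i,c+1),\ (i+1,c),\ (i-1,c-1),\\
\ \ 0&\text{otherwise.}
\end{cases}
\end{aligned}
\end{equation}
We call these six letters the neighbors of $\alpha$. They are distinct, since $N\geq3$ and $p$ is odd.

For $\hgl_{pN}^{\,0}$ the role of $k$ is played by $-pN=0$. So the corresponding set of letters is $\widetilde X=(\Z/pN\Z)\times\F$, and \eqref{eq:orders} holds for $\widetilde X$ with the same sequence $(\lambda_i)$. For a coset $\Gamma\in\F/\F_p$ let $\widetilde X_\Gamma=(\Z/pN\Z)\times\Gamma$. This subset contains the neighbors of all its elements. By Lemma \ref{lem:local}(b),
\begin{equation}\label{eq:big}
R^{pN}_0(\Lambda)=\prod_{\Gamma\in\F/\F_p}R(\widetilde X_\Gamma).
\end{equation}
By Lemma \ref{lem:local}(c), a factor equals $1$ unless $\Gamma$ contains some $\lambda_i$.

Since $pk=0$, there is a natural map $\widetilde X\to X$, and it respects neighbors. It is injective on each $\widetilde X_\Gamma$: if $c$ and $c-nk$ both lie in $\Gamma$, then $p$ divides $n$, because $k\notin\F_p$. Let $\mathcal C\subset\F/\F_p$ be any set of representatives for the cosets of $\F_p+\F_pk$. The images of the sets $\widetilde X_\Gamma$, $\Gamma\in\mathcal C$, form a partition of $X$ into subsets closed under taking neighbors. By \eqref{eq:orders} and Lemma \ref{lem:local}(a),(b),
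\begin{equation}\label{eq:small}
R^N_\kappa(\lambda)=\prod_{\Gamma\in\mathcal C}\overline{R(\widetilde X_\Gamma)} .
\end{equation}
The set $\F/\F_p$ is the disjoint union of the $p$ sets of representatives $\mathcal C+jk$, $j\in\F_p$. So (a) follows from \eqref{eq:big} and \eqref{eq:small}.

If $\lambda$ is non-resonant, we can choose $\mathcal C$ so that it contains the cosets $\lambda_a+\F_p$, $1\leq a\leq N$. For $\Gamma\in\mathcal C$, we then have $\lambda_{a+jN}\in\Gamma$ if and only if $p\mid j$ and $\lambda_a\in\Gamma$. Thus only the cosets $\lambda_a+\F_p$ contribute to \eqref{eq:small}, and on them the data \eqref{eq:orders} do not depend on $k$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For $N=1$ the statement is \eqref{eq:rank1}. Let $N\geq3$, and put
$$
S=\chi^N_\kappa(\lambda;\xi,q),\qquad S_0=P_N(\xi,q)\,\chi^N_0(\lambda;\xi,q^p).
$$
Extend $\F$ by a transcendental element $\tau$. The weight $\lambda$ is non-resonant for $\tau$. By Proposition \ref{prop:rank}, Lemma \ref{lem:cover}(b) and Proposition \ref{prop:lower}(a),
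$$
S=R^N_\kappa(\lambda)=R^N_\tau(\lambda)=\chi^N_\tau(\lambda)\geq S_0 .
$$
On the other hand, Lemma \ref{lem:cover}(a) and the inequality in Proposition \ref{prop:rank} give
$$
S^p=\overline{R^{pN}_0(\Lambda)}\leq\overline{\chi^{pN}_0(\Lambda)} .
$$

Apply Proposition \ref{prop:upper} $p-1$ times, splitting $\gl_{pN}$ into $p$ blocks of size $N$. We find that $\chi^{pN}_0(\Lambda)$ is at most the product of the characters $\chi^N_0(\lambda-jk)$ of the blocks and of the factors $[\deg y]$. Here $y$ runs over the basis elements of $\mf n_-$ which lie outside the diagonal blocks.

By \eqref{eq:shift}, after the substitution each block contributes $\chi^N_0(\lambda;\xi,q^p)$. The degrees of the elements $y$ become the monomials $q^n\xi_a/\xi_b$ with $n\geq1$, $p\nmid n$ and $1\leq a,b\leq N$. Each triple $(n,a,b)$ occurs $p$ times, once for each block column. Therefore $S^p\leq S_0^p$.

The series $S\geq S_0$ have non-negative coefficients and constant term $1$. Hence $0\geq S^p-S_0^p\geq S-S_0\geq0$, and $S=S_0$.

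Finally, let $N=2$, and write $Q=Q_{2,1}$. By Propositions \ref{prop:lower}(b) and \ref{prop:upper}, together with \eqref{eq:shift} and \eqref{eq:rank1},
$$
\chi^3_\kappa(\lambda+\tau,0)=Q\,P_1\,\chi^2_\kappa(\lambda),\qquad
\chi^3_0(\lambda+\tau,0)=Q\,\chi^2_0(\lambda).
$$
The weight $(\lambda+\tau,0)$ is non-resonant for $\kappa$, so the case $N=3$ applies to it. Since $P_3(\xi,q)\,Q(\xi,q^p)=P_2(\xi,q)\,P_1\,Q(\xi,q)$, cancelling the invertible series $QP_1$ gives the statement for $N=2$.
\end{proof}

\subsection{The simple affine vertex algebra and decomposition numbers}

Suppose that $p\nmid N$. Then $\hgl_N^{\,\kappa}$ is the sum of $\widehat{\mf{sl}}_N$ at level $k$ and of a commuting Heisenberg algebra of level $N\kappa$. So the irreducible characters of $\widehat{\mf{sl}}_N$ are $\chi^N_\kappa(\lambda)/P_1$ for $\kappa\neq0$, and $\chi^N_0(\lambda)$ at the critical level. Denote by $L_k(\mf{sl}_N)$ the irreducible vacuum module, that is, the simple affine vertex algebra.

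\begin{corollary}\label{cor:sl}
Let $p$ be odd, $p\nmid N$ and $k\notin\F_p$. Then Theorem \ref{th:main} holds for $\widehat{\mf{sl}}_N$, with $P_N/P_1$ in place of $P_N$. In particular,
$$
\ch L_k(\mf{sl}_N)(\xi,q)=\frac{P_N(\xi,q)}{P_1}\,\ch L_{-N}(\mf{sl}_N)(\xi,q^p).
$$
\end{corollary}

We return to arbitrary $N$. The baby Verma module $Z_\kappa(\lambda)$ is the quotient of the Verma module by the submodule generated by the vectors $(x^p-x^{[p]})v$, $x\in\mf n_-$. Its character is $\prod[\deg y]$, the product over a basis of $\mf n_-$. Its graded decomposition numbers $m_\kappa(\lambda;\nu,n)$ are determined by
\begin{equation}\label{eq:dec}
\ch Z_\kappa(\lambda)=\sum_{\nu\in\Z^N,\ n\geq0}m_\kappa(\lambda;\nu,n)\,\xi^\nu q^n\,\chi^N_\kappa(\lambda+\nu).
\end{equation}

\begin{corollary}
Under the assumptions of Theorem \ref{th:main}, we have $m_\kappa(\lambda;\nu,n)=0$ if $p\nmid n$, and $m_\kappa(\lambda;\nu,pn)=m_0(\lambda;\nu,n)$.
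\end{corollary}

\begin{proof}
In \eqref{eq:dec} for the critical level, replace $q$ by $q^p$ and multiply by $P_N$. The left side becomes $\ch Z_\kappa(\lambda)$. All weights $\lambda+\nu$ are non-resonant, so Theorem \ref{th:main} turns the right side into an expansion of the form \eqref{eq:dec} at level $\kappa$. Such an expansion is unique, since all characters have constant term $1$.
\end{proof}

\subsection{Explicit formulas}\label{sec:examples}

In the following examples $\kappa\notin\F_p$ and $k=\kappa-N$.

\begin{example}
Let $p$ divide $N+1$. Then the critical level $-N$ equals $1$. The lattice vertex algebra of type $A_{N-1}$ over $\F$ is generated by its currents \cite{DG}, and it is simple because $p\nmid N$ \cite{Mu}. So it is $L_1(\mf{sl}_N)$, and Corollary \ref{cor:sl} gives
$$
\ch L_k(\mf{sl}_N)=\frac{P_N(\xi,q)}{P_1\prod_{n\geq1}(1-q^{pn})^{N-1}}
\sum_{\nu\in\Z^N,\ \sum\nu_a=0}\xi^\nu q^{p|\nu|^2/2}.
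$$
The case $N=2$, $p=3$ is that of the counterexample in \cite{ATV}. The formula shows that there the maximal graded ideal of the quotient by the $p$-center starts in conformal weight $6$, where it has dimension $5$.
\end{example}

\begin{example}
Let $p$ divide $N$. Then $\mf{sl}_N\otimes\F[t^{\pm1}]$ is an ideal of $\hgl_N^{\,0}$, and the quotient is a Heisenberg algebra of level $1$. Hence $\chi^N_0(0)=P_1$, and the irreducible vacuum module of $\hgl_N^{\,\kappa}$ has the character
$$
\chi^N_\kappa(0)=\prod_{n\geq1,\ p\nmid n}\Big([q^{pn}]\prod_{a,b=1}^N[q^n\xi_a/\xi_b]\Big).
$$
\end{example}

\begin{example}
Let $p>N$, and let $\lambda=-\rho$, that is, $\lambda_a-\lambda_{a+1}=-1$ for $1\leq a<N$. By Mathieu's theorem \cite{Mat}, the critical character is $\prod_\alpha[e^{-\alpha}]$, the product over the positive real roots. By Corollary \ref{cor:sl}, the irreducible $\widehat{\mf{sl}}_N$-module of level $k$ with this highest weight has the character
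$$
\prod_{\alpha>0\ \mathrm{real}}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}
\ \prod_{n\geq1,\ p\nmid n}\Big(\frac{1-q^{pn}}{1-q^n}\Big)^{N-1}.
$$
\end{example}

\end{document}
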